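\documentclass[12pt, reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\numberwithin{equation}{section}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ra}{\rightarrow}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Fano fourfolds without anti-canonical divisors]{On the existence of smooth Fano fourfolds without anti-canonical divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct smooth Fano fourfolds of Picard number one in characteristic two which have no anti-canonical divisor, have $\chi(\cO_X)=0$, and do not lift to characteristic zero. For each of these three properties, four is the smallest possible dimension.
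\end{abstract}

\maketitle

\section{Introduction}

A smooth projective variety $X$ is called Fano if ${-}K_X$ is ample, and weak Fano if ${-}K_X$ is nef and big. The classical study of a Fano variety begins with the choice of a member of $|{-}K_X|$, and so a basic question is whether such a member always exists. Over $\mathbb{C}$, a positive answer is predicted by the effective non-vanishing conjecture of Ambro and Kawamata (\cite{Am99}, \cite{Ka00}), and Kawamata proved it for fourfolds in \cite{Ka00}. This article is concerned with the same question in positive characteristic, and with the related question of whether $X$ lifts to characteristic zero.

Up to dimension three both answers are positive. This is classical for curves and surfaces. For a Fano threefold $X$ in characteristic $p$, the groups $H^i(X,\cO_X)$ vanish for $i>0$ and $\Pic(X)$ is torsion free, see \cite{SB97} and \cite[Thm.2.4]{Ta23}. Kawakami and Tanaka proved that $X$ lifts to the Witt vectors and satisfies Kodaira vanishing (\cite[Thms.A, B]{KT25}, \cite{KT24}). By Riemann--Roch, $h^0({-}K_X)=\frac12({-}K_X)^3+3$.

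In higher dimensions Kodaira vanishing can fail on Fano varieties. Haboush and Lauritzen \cite{HL93} found a sixfold in characteristic two on which it fails. Totaro \cite{To19} found examples in every characteristic, the smallest of dimension five, and observed that some of his examples do not lift. All these varieties are homogeneous and have very ample anti-canonical class. Recently Waldron and Witaszek \cite{WW26}, using a quotient by a foliation, constructed a Fano fourfold in characteristic two with $h^1(\cO_X)=1$ and without free rational curves. In particular, the failure of Kodaira vanishing in dimension four is due to them. We have not found in the literature a smooth Fano variety, of any dimension or characteristic, for which $|{-}K_X|$ is shown to be empty. Our goal is to construct one in dimension four.

Let $k$ be an algebraically closed field of characteristic two and let $n\ge 3$. Consider the derivation
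$$D=\sum_{i=0}^n x_i^2\frac{\partial}{\partial x_i}$$
of $S=k[x_0,\dots,x_n]$, and the graded subring $R=\ker D$. This is the characteristic two case of the vector field which Hirokado \cite{Hi99} used to construct a non-liftable Calabi--Yau threefold in characteristic three, and which Ekedahl \cite{Ek03} studied on projective spaces of any dimension.

\begin{definition}\label{def}
Put $V_n=\Proj R$. For an even integer $d\ge 4$, let $X_{n,d}\subset V_n$ be the zero scheme of a general element of $R_d$.
\end{definition}

We prove the following statements about these varieties.

\begin{theorem}[=Theorem \ref{fourfold}]
The scheme $X=X_{5,4}$ is a smooth Fano fourfold with $({-}K_X)^4=2$ and $\Pic(X)\simeq \bZ K_X\oplus(\bZ/2)^6$, and
\begin{enumerate}
\item the linear system $|{-}K_X|$ is empty;
\item $h^i(\cO_X)=1,0,0,1,0$ for $i=0,\dots,4$, so that $\chi(\cO_X)=0$;
\item $H^i(X,\omega_X^{\otimes i})\ne 0$ for $i=1,2,3$;
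\item $X$ lifts neither to characteristic zero nor to $W_2(k)$.
\end{enumerate}
\end{theorem}

\begin{theorem}[=Theorem \ref{alldim}]
In every dimension $m\ge 4$ there is a smooth Fano variety over $k$ with empty anti-canonical system which does not lift to characteristic zero. If $m$ is even, it can be chosen of Picard number one.
\end{theorem}

\begin{theorem}[=Theorem \ref{threefold}]
The threefold $V_3$ is terminal and $\mathbb{Q}$-factorial of Picard number one, ${-}K_{V_3}$ is ample, and $H^2(V_3,L^{-1})\neq 0$ for an ample line bundle $L$. The blow-up $\sigma\colon W\ra V_3$ of its singular points is a smooth weak Fano threefold with $H^1(W,\omega_W\otimes\sigma^*L)\ne 0$.
\end{theorem}

Combined with the known results on threefolds, this shows that every smooth Fano variety of dimension $m$, over every algebraically closed field, has an anti-canonical divisor if and only if $m\le 3$. The same bound holds for the equality $\chi(\cO_X)=1$ and for liftability. The third theorem shows that the vanishing theorem of Kawakami and Tanaka extends neither to terminal singularities nor to nef and big line bundles on weak Fano threefolds. Remark \ref{open} lists what is not decided here, and the Appendix tabulates the cohomology of the fourfold.

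We fix the following notation. We write $V=V_n$, $T=k[x_0^2,\dots,x_n^2]$ and $R_+=\bigoplus_{j>0}R_j$. The inclusions $T\subset R\subset S$ give finite morphisms
$$\bP^n\xrightarrow{\ \pi\ } V\xrightarrow{\ \rho\ }\Proj T\simeq\bP^n,$$
both of which are homeomorphisms. The sheaf associated with the graded module $R(j)$ is denoted by $\cO_V(j)$. The sheaf $\cO_V(2)=\rho^*\cO(1)$ is invertible, ample and generated by the $x_i^2$, and $\cO_V(j+2)=\cO_V(j)\otimes\cO_V(2)$. Finally, we put
$$\Sigma=\bP^n(\bF_2),\qquad V^\circ=V\setminus\pi(\Sigma),\qquad p_{ij}=D(x_ix_j)=x_ix_j(x_i+x_j).$$

\section{Preliminaries}

In characteristic two $D^2$ is a derivation. It kills every $x_i$, so $D^2=0$. The ring $R$ is normal, since it is the intersection of $S$ with a subfield of the fraction field of $S$. We shall need two further facts about $R$. The first is the classical computation of the Bockstein homology of a product of infinite real projective spaces.

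\begin{lemma}\label{exact}
We have $D(S)=R_+$. In particular, $R_1=0$.
\end{lemma}
\begin{proof}
In one variable $D(x^m)=mx^{m+1}$. Thus the kernel is spanned by the even powers of $x$, and the image by the positive even powers. The complex $S_0\ra S_1\ra S_2\ra\cdots$ with differential $D$ is the tensor product of $n+1$ copies of the complex in one variable. By the K\"unneth formula its cohomology is $k$, placed in degree zero. Finally, $R_1=D(S_0)=0$.
\end{proof}

\begin{lemma}\label{dual}
There is an isomorphism of graded $R$-modules $\Hom_T(R_+,T)\simeq R(n+2)$.
\end{lemma}
\begin{proof}
The monomials $x_I=\prod_{i\in I}x_i$, for $I\subset\{0,\dots,n\}$, form a basis of $S$ over $T$. Let $\tau\colon S\ra T$ be the coefficient of $x_0\cdots x_n$. The map $f\mapsto\tau(f\,\cdot\,)$ is an isomorphism $S\ra\Hom_T(S,T)$ of degree $-(n+1)$. The operator $D$ is $T$-linear and $D(x_I)=\sum_{i\in I}x_i^2x_{I\setminus\{i\}}$. Hence $\tau\circ D=0$. It follows that $\tau(f\,Dh)=\tau(h\,Df)$ for all $f,h\in S$ and, by Lemma \ref{exact}, that $\tau(R)=0$.

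The map $D\colon S\ra R_+$ is an $R$-linear surjection of degree one with kernel $R$. Composition with it identifies $\Hom_T(R_+,T)$ with $\{f\in S:\tau(fR)=0\}$, a homomorphism of degree $j$ corresponding to a polynomial of degree $j+n+2$. This set contains $R$, because $\tau(R)=0$. Conversely, if $\tau(fR)=0$, then $\tau(h\,Df)=\tau(f\,Dh)=0$ for all $h\in S$, and so $Df=0$.
\end{proof}

\section{The quotient $V_n$ of projective space}

By Lemma \ref{exact}, for every $j\in\bZ$ there is an exact sequence
\begin{equation}\label{seq}
0\ra\cO_V(j)\ra\pi_*\cO_{\bP^n}(j)\xrightarrow{\ D\ }\cO_V(j+1)\ra 0.
\end{equation}
In this section we use it to compute the cohomology of $V$, and we then describe $V^\circ$.

\begin{proposition}\label{cohV}
We have $\omega_V\simeq\cO_V(-n)$ and $H^0(V,\cO_V(j))=R_j$. For $1\le i\le n-1$, the space $H^i(V,\cO_V(j))$ is one-dimensional if $j=-i$ and is zero otherwise.
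\end{proposition}
\begin{proof}
The canonical sheaf of $\Proj T$ is associated with $T(-2n-2)$. By duality for the finite morphism $\rho$, the sheaf $\omega_V$ is associated with $\Hom_T(R,T(-2n-2))$. Replacing $R$ by $R_+$ does not change this sheaf, so Lemma \ref{dual} gives $\omega_V\simeq\cO_V(-n)$.

By (\ref{seq}), $H^0(\cO_V(j))$ is the kernel of $D\colon S_j\ra S_{j+1}$, which is $R_j$. The middle term of (\ref{seq}) has no cohomology in degrees $1,\dots,n-1$. Therefore
$$H^1(\cO_V(j))\simeq R_{j+1}/D(S_j),\qquad H^i(\cO_V(j))\simeq H^{i-1}(\cO_V(j+1))\quad(2\le i\le n-1).$$
By Lemma \ref{exact}, the first group is $k$ for $j=-1$ and is zero otherwise. The claim follows by induction on $i$.
\end{proof}

\begin{lemma}\label{local}
The variety $V^\circ$ is smooth. Over $V^\circ$ the morphism $\pi$ is flat of degree two, $\cO_V(1)$ is invertible, $\cO_V(j)=\cO_V(1)^{\otimes j}$, and $\pi^*\cO_V(j)=\cO_{\bP^n}(j)$.
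\end{lemma}
\begin{proof}
The $p_{ij}$ all vanish at a point exactly when its non-zero coordinates are equal, that is, when it lies in $\Sigma$. So it suffices to work over the open set where $p=p_{ij}\in R_3$ is non-zero. Since $p^2=x_i^2x_j^2(x_i+x_j)^2$, the element $p/x_i^2$ is a unit of degree one in $R[1/p]$. This gives the statements about the sheaves $\cO_V(j)$.

The element $\theta=x_ix_j/p$ has degree $-1$ and satisfies $D\theta=1$. Every $f\in S[1/p]$ can be written as $f=D(\theta f)+\theta\,Df$. If $a+\theta b=0$ with $a,b\in R[1/p]$, then applying $D$ gives $b=0$. Hence
\begin{equation}\label{split}
S[1/p]=R[1/p]\oplus\theta R[1/p].
\end{equation}
Taking degree zero parts, we see that $\pi$ is flat of degree two over this open set. Regularity descends along faithfully flat morphisms, so $V^\circ$ is smooth.
\end{proof}

In characteristic two a base point free linear system need not have a smooth member. The next lemma provides what is needed for Bertini's argument.

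\begin{lemma}\label{jets}
Let $d\ge 4$ be even and let $Q\in V^\circ$ be a closed point. Then the map $R_d\ra\cO_V(d)\otimes\cO_{V,Q}/\mathfrak{m}_Q^2$ is surjective.
\end{lemma}
\begin{proof}
Let $P=\pi^{-1}(Q)$. After permuting the variables we may assume that $p_{01}(P)\ne 0$. Put $u_i=x_i/x_0$. The space $R_d$ contains $x_0^d$, $x_0^{d-2}x_1^2$ and $x_0^{d-4}D(x_0x_1x_j)$ for $2\le j\le n$. Dividing by $x_0^d$, we obtain the functions
$$1,\qquad u_1^2,\qquad g_j=u_1u_j(1+u_1+u_j)\quad(2\le j\le n).$$
It suffices to show that the ideal $J\subset\cO_{V,Q}$ generated by $u_1^2-u_1(P)^2$ and the $g_j-g_j(P)$ is the maximal ideal.

The function $g_j$ involves only $u_1$ and $u_j$, and $\partial g_j/\partial u_j=u_1+u_1^2=p_{01}/x_0^3$ does not vanish at $P$. Thus $t=u_1-u_1(P)$ and the $g_j-g_j(P)$ form a regular system of parameters of $\cO_{\bP^n,P}$. Since $u_1^2-u_1(P)^2=t^2$, the ideal $J\cO_{\bP^n,P}$ has colength two. By Lemma \ref{local}, $\cO_{\bP^n,P}$ is free of rank two over $\cO_{V,Q}$. Therefore $J$ has colength one.
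\end{proof}

\section{Hypersurfaces in $V_n$}

In this section $n\ge 4$, the integer $d\ge 4$ is even, and $X=X_{n,d}$ is the zero scheme of a general $g\in R_d$. We write $\cO_X(j)=\cO_V(j)|_X$. We denote by $Y\subset\bP^n$ the hypersurface $g=0$, which is the scheme-theoretic preimage of $X$.

\begin{proposition}\label{cohX}
The scheme $X$ is a smooth connected projective variety of dimension $n-1$ contained in $V^\circ$. The sheaf $\cO_X(1)$ is an ample line bundle of degree $d/2$, and $\omega_X\simeq\cO_X(d-n)$. Moreover,
\begin{enumerate}
\item $H^0(X,\cO_X(1))=0$;
\item for $1\le i\le n-2$, the space $H^i(X,\cO_X(j))$ is one-dimensional if $j=-i$ or $j=d-1-i$, and is zero otherwise.
\end{enumerate}
\end{proposition}
\begin{proof}
The line bundle $\cO_V(d)$ is globally generated, so $X$ avoids the finite set $\pi(\Sigma)$. By Lemma \ref{jets}, being singular at a given point of $V^\circ$ imposes $n+1$ independent linear conditions on $g$. Since $\dim V^\circ=n$, a general $X$ is smooth. By Lemma \ref{local}, the morphism $Y\ra X$ is finite and flat of degree two, and $\cO_X(1)$ is a line bundle which pulls back to $\cO_Y(1)$. Hence it is ample of degree $d/2$. The formula for $\omega_X$ follows from Proposition \ref{cohV} by adjunction.

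Consider the exact sequence
$$0\ra\cO_V(j-d)\xrightarrow{\ g\ }\cO_V(j)\ra\cO_X(j)\ra 0.$$
For $1\le i\le n-1$, at most one of the groups $H^i(\cO_V(j-d))$ and $H^i(\cO_V(j))$ is non-zero by Proposition \ref{cohV}, so the map between them vanishes. We obtain exact sequences
\begin{equation}\label{h0}
0\ra R_j/gR_{j-d}\ra H^0(\cO_X(j))\ra H^1(\cO_V(j-d))\ra 0
\end{equation}
and, for $1\le i\le n-2$,
$$0\ra H^i(\cO_V(j))\ra H^i(\cO_X(j))\ra H^{i+1}(\cO_V(j-d))\ra 0.$$
The second one gives (2). The last term of (\ref{h0}) vanishes unless $j=d-1$, and $d-1\ge 3$. Hence $H^0(\cO_X)=k$, so $X$ is connected, and $H^0(\cO_X(1))=R_1=0$ by Lemma \ref{exact}.
\end{proof}

\begin{proposition}\label{pic}
We have $\Pic(X)\simeq\bZ\,[\cO_X(1)]\oplus(\bZ/2)^{n+1}$.
\end{proposition}
\begin{proof}
The Picard group of any complete intersection of dimension at least three in projective space, singular or not, is freely generated by $\cO(1)$, see \cite[Exp.XII, Cor.3.7]{SGA2}. Applying this to $Y$, we get $\Pic(X)=\bZ\,[\cO_X(1)]\oplus N$, where $N$ is the kernel of $\Pic(X)\ra\Pic(Y)$. We shall identify $N$ with the group of linear forms with coefficients in $\bF_2$, by the usual method of descent along a derivation.

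We identify the topological spaces of $X$ and $Y$. Since $Dg=0$, the derivation $D$ induces $\cO_X$-linear maps $\cO_Y(j)\ra\cO_Y(j+1)$. By (\ref{split}), their kernels are the sheaves $\cO_X(j)$. For a line bundle $M$ on $X$, consider
$$\nabla=1\otimes D\colon M\otimes\cO_Y(j)\ra M\otimes\cO_Y(j+1).$$
This operator satisfies the Leibniz rule and $\nabla^2=0$, and for $j=0$ its kernel is $M$.

Suppose that $M\in N$, and let $e$ be a global generator of $M\otimes\cO_Y$. It is unique up to a constant. Since $d\ge4$, we have $H^0(\cO_Y(j))=S_j$ for $j=1,2$. So we may write $\nabla e=\ell e$, where $\ell=\sum c_ix_i$ depends only on $M$ and is additive in $M$. The equation $\nabla^2e=0$ reads $D\ell+\ell^2=0$, that is, $c_i=c_i^2$ for all $i$. If $\ell=0$, then $e$ is a nowhere vanishing section of $M$. Thus $M\mapsto\ell$ embeds $N$ into $\bF_2^{\,n+1}$.

Conversely, let $\ell$ have coefficients in $\bF_2$, so that $D\ell=\ell^2$. Let $M_\ell$ be the kernel of $D+\ell\colon\cO_Y\ra\cO_Y(1)$. Near a closed point $y\in Y$ there is a section $\theta$ of $\cO_Y(-1)$ with $D\theta=1$. Adding a constant multiple of a local generator of $\cO_X(-1)$, we may assume that $\theta(y)=0$. Then $f=1+\ell\theta$ is a unit near $y$, and $Df=\ell^2\theta+\ell=\ell f$. If $h$ is any local section of $M_\ell$, then $D(h/f)=0$. Hence $M_\ell=f\cO_X$ near $y$. It follows that $M_\ell$ is a line bundle on $X$ and that the multiplication map $M_\ell\otimes\cO_Y\ra\cO_Y$ is an isomorphism. The generator corresponding to $1$ is locally $e=f\otimes f^{-1}$, and $\nabla e=(Df/f)e=\ell e$.
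\end{proof}

\section{Fano hypersurfaces}

By a lift of $X$ to characteristic zero we mean a flat proper scheme with closed fiber $X$ over a noetherian local domain whose fraction field has characteristic zero. Arbitrary ramification is allowed.

\begin{proposition}\label{nolift}
Let $d$ be even and $4\le d<n$. Then $X=X_{n,d}$ is a smooth Fano variety of Picard number one with $\chi(\cO_X)=0$. It lifts neither to characteristic zero nor to $W_2(k)$.
\end{proposition}
\begin{proof}
The variety $X$ is Fano by Proposition \ref{cohX} and has Picard number one by Proposition \ref{pic}. By Serre duality, $H^{n-1}(\cO_X)=0$. By Proposition \ref{cohX}(2), the only non-zero group $H^i(\cO_X)$ with $i>0$ is therefore $H^{d-1}(\cO_X)\simeq k$. Since $d-1$ is odd, $\chi(\cO_X)=0$.

Suppose that $X$ has a lift to characteristic zero, with generic fiber $X_\eta$. Smoothness and ampleness are open conditions, so $X_\eta$ is smooth and ${-}K_{X_\eta}$ is ample. Kodaira vanishing gives $\chi(\cO_{X_\eta})=h^0(\cO_{X_\eta})>0$. This contradicts the constancy of the Euler characteristic in a flat family.

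If a smooth projective variety $Z$ in characteristic $p$ lifts to $W_2(k)$ and $A$ is an ample line bundle on it, then $H^i(Z,A^{-1})=0$ for $i<\min(p,\dim Z)$, by \cite[Cor.2.8]{DI87}. For $p=2$ this covers $i=1$. Since $H^1(X,\cO_X(-1))\ne0$, the variety $X$ does not lift to $W_2(k)$.
\end{proof}

\begin{theorem}\label{fourfold}
The scheme $X=X_{5,4}$ is a smooth Fano fourfold with $({-}K_X)^4=2$ and $\Pic(X)\simeq \bZ K_X\oplus(\bZ/2)^6$, and
\begin{enumerate}
\item the linear system $|{-}K_X|$ is empty;
\item $h^i(\cO_X)=1,0,0,1,0$ for $i=0,\dots,4$, so that $\chi(\cO_X)=0$;
\item $H^i(X,\omega_X^{\otimes i})\ne 0$ for $i=1,2,3$;
\item $X$ lifts neither to characteristic zero nor to $W_2(k)$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Proposition \ref{cohX}, $X$ is a smooth fourfold and $\omega_X^{-1}\simeq\cO_X(1)$ is ample of degree $2$. The Picard group is given by Proposition \ref{pic}. Statement (1) is Proposition \ref{cohX}(1), and (3) is the case $j=-i$ of Proposition \ref{cohX}(2). Statements (2) and (4) were obtained in Proposition \ref{nolift} and its proof.
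\end{proof}

\begin{theorem}\label{alldim}
In every dimension $m\ge 4$ there is a smooth Fano variety over $k$ with empty anti-canonical system which does not lift to characteristic zero. If $m$ is even, it can be chosen of Picard number one.
\end{theorem}
\begin{proof}
If $m$ is even, take $X_{m+1,m}$. Its anti-canonical bundle is $\cO(1)$, and Propositions \ref{cohX} and \ref{nolift} apply. If $m$ is odd, take $Z=X_{m,m-1}\times\bP^1$. The K\"unneth formula gives $h^0({-}K_Z)=0$ and $\chi(\cO_Z)=0$. The second equality rules out a lift, as in the proof of Proposition \ref{nolift}.
\end{proof}

\begin{remark}
On the fourfold $X$, the class ${-}K_X$ is the only non-effective class among the $64$ classes numerically equivalent to it. Indeed, a non-zero linear form $\ell$ over $\bF_2$ satisfies $(D+\ell)\ell=0$, and so defines a non-zero section of $M_\ell\otimes\cO_X(1)$.
\end{remark}

\begin{remark}\label{open}
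Our examples say nothing about the conjecture of Ambro and Kawamata over $\mathbb{C}$, nor about Fano fourfolds in odd characteristic. The fourfold $X$ is not isomorphic to the one in \cite{WW26}, because $H^1(X,\cO_X)=0$. We have not determined whether the two are deformation equivalent.
\end{remark}

\section{The threefold $V_3$ and its blow-up}

For $\mathbb{Q}$-divisors, Kawamata--Viehweg vanishing already fails on smooth rational surfaces, as Cascini and Tanaka \cite{CT18} showed by blowing up the rational points of the plane over a finite field. The case $n=3$ of Proposition \ref{cohV} gives a failure for line bundles on a weak Fano threefold.

\begin{theorem}\label{threefold}
The threefold $V_3$ is terminal and $\mathbb{Q}$-factorial of Picard number one, ${-}K_{V_3}$ is ample, and $H^2(V_3,L^{-1})\neq 0$ for an ample line bundle $L$. The blow-up $\sigma\colon W\ra V_3$ of its singular points is a smooth weak Fano threefold with $H^1(W,\omega_W\otimes\sigma^*L)\ne 0$.
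\end{theorem}
\begin{proof}
Write $V=V_3$ and $L=\cO_V(2)$. By Proposition \ref{cohV}, $H^2(V,L^{-1})\simeq k$ and $\omega_V\simeq\cO_V(-3)$. Since $\pi\colon\bP^3\ra V$ is finite of degree two, $V$ has Picard number one and ${-}K_V$ is ample with $({-}K_V)^3=27/2$.

Let us describe $V$ near the $15$ points of $\pi(\Sigma)$. The group $\mathrm{GL}_4(\bF_2)$ commutes with $D$, because $D\ell=\ell^2$ for every linear form $\ell$ over $\bF_2$. It is transitive on $\Sigma$, so it suffices to consider $P=(1:0:0:0)$. The functions $y_i=x_i/(x_0+x_i)$, for $i=1,2,3$, identify a neighborhood of $P$ with a neighborhood of the origin in $\mathbb{A}^3$. We have $Dy_i=x_0y_i$. Thus $x_0^{-1}D$ acts on functions as $\sum y_i\,\partial/\partial y_i$, whose kernel in $k[y_1,y_2,y_3]$ is spanned by the monomials of even degree. Hence a neighborhood of $\pi(P)$ is isomorphic to a neighborhood of the vertex of the cone over the Veronese surface.

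Consequently $V$ is $\mathbb{Q}$-factorial, $W$ is smooth, and $R\sigma_*\cO_W=\cO_V$. The exceptional divisor $E$ consists of $15$ disjoint planes with normal bundle $\cO(-2)$, and $K_W=\sigma^*K_V+\frac12E$. In particular $V$ is terminal, and
$$({-}K_W)^3=\frac{27}{2}-15\cdot\frac{4}{8}=6.$$

We claim that $|{-}K_W|$ is free. Near $\pi(P)$, the sections of $\cO_V(3)$ are the products $x_0^3f$, where $f$ lies in the module generated by $y_1,y_2,y_3$. So if $B$ is the divisor of a non-zero element of $R_3$, then $\sigma^*B-\frac12E$ is an effective member of $|{-}K_W|$. The members given by the $p_{ij}$ have no common point outside $E$. Moreover $p_{0i}=x_0^3y_i/(1+y_i)^2$, so the members given by $p_{01},p_{02},p_{03}$ cut out the three coordinate lines on the plane over $\pi(P)$. Hence there is no base point on this plane, and by symmetry there is none on $E$. This proves the claim, and so $W$ is weak Fano.

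Finally, $H^1(W,\omega_W\otimes\sigma^*L)$ is dual to $H^2(W,\sigma^*L^{-1})=H^2(V,L^{-1})\ne0$.
\end{proof}

\section{Appendix}

The table gives $h^i(X,\cO_X({-}jK_X))$ for $X=X_{5,4}$. The row $h^0$ comes from (\ref{h0}) and the recursion $\dim R_{j+1}=\dim S_j-\dim R_j$, valid for $j\ge0$. The three middle rows come from Proposition \ref{cohX}, and they vanish for all $j$ outside the range shown. The row $h^4$ follows by Serre duality. The alternating sums are the values of the polynomial
$$\chi({-}jK_X)=\tfrac{1}{12}\,j(j+1)(j^2+j+4).$$

\begin{center}
\begin{tabular}{|c||c|c|c|c|c|c|c|c|c|c|}
\hline
$j$   & $-5$ & $-4$ & $-3$ & $-2$ & $-1$ & $0$ & $1$ & $2$ & $3$ & $4$ \\ \hline\hline
$h^0$ & 0 & 0 & 0 & 0 & 0 & 1 & 0 & 6 & 16 & 40 \\ \hline
$h^1$ & 0 & 0 & 0 & 0 & 1 & 0 & 0 & 1 & 0 & 0 \\ \hline
$h^2$ & 0 & 0 & 0 & 1 & 0 & 0 & 1 & 0 & 0 & 0 \\ \hline
$h^3$ & 0 & 0 & 1 & 0 & 0 & 1 & 0 & 0 & 0 & 0 \\ \hline
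$h^4$ & 40 & 16 & 6 & 0 & 1 & 0 & 0 & 0 & 0 & 0 \\ \hline\hline
$\chi$ & 40 & 16 & 5 & 1 & 0 & 0 & 1 & 5 & 16 & 40 \\ \hline
\end{tabular}
\end{center}

\end{document}
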